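\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title{Generic Pointwise Bounds and Blow-up Profiles for Systems of Nonlinear Fractional Parabolic Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
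We describe the generic singularities of the system
\[
(\partial_t-\Delta)^\alpha u=v^\lambda,\qquad (\partial_t-\Delta)^\beta v=u^\sigma
\]
when it starts from rest and is driven by nonnegative forcing terms. The dimension and the orders $\alpha,\beta>0$ are arbitrary, and the only condition on the exponents is $\lambda\sigma>1$.

Blow-up occurs at the self-similar rate for an open dense set of the data which blow up. Along every ray of data the exceptional amplitudes have zero $\frac12$-dimensional Hausdorff measure. Generically there is exactly one blow-up point. When $\alpha,\beta\le1$, an open dense set of data has one explicit space-time profile with a logarithmic correction. When $\alpha+\beta$ is large, generic blow-up is not asymptotically self-similar.
\end{abstract}

\section{Introduction}\label{sec1}

This paper concerns the size and shape, near the blow-up time, of nonnegative solutions of the system
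\begin{equation}\label{sys}
\begin{rcases}
(\partial_t-\Delta)^\alpha u=v^\lambda+f\\
(\partial_t-\Delta)^\beta v=u^\sigma+g^\kappa
\end{rcases}
\quad\text{in }\R^n\times(-\infty,T),\ n\ge1,
\end{equation}
\begin{equation}\label{ic}
u=v=0\quad\text{in }\R^n\times(-\infty,0).
\end{equation}
Here $f,g\ge0$ are given and $\alpha,\beta,\lambda,\sigma$ are positive constants with
\begin{equation}\label{par}
\lambda\sigma>1,\qquad\sigma\ge1,\qquad\kappa:=\max\{1,1/\lambda\}.
\end{equation}
The condition $\sigma\ge1$ can always be arranged by interchanging the equations. The exponent $\kappa$ only fixes how the second forcing term is parametrized when $\lambda<1$.

Following Taliaferro \cite{T1,T2}, we regard the fully fractional heat operator $(\partial_t-\Delta)^\alpha$ as the inverse of the space-time convolution
\[
J_\alpha F=\Phi_\alpha*F,\qquad
\Phi_\alpha(x,t)=\frac{t^{\alpha-1}}{\Gamma(\alpha)}\frac{e^{-|x|^2/4t}}{(4\pi t)^{n/2}}\chi_{(0,\infty)}(t).
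\]
Thus \eqref{sys} means $u=J_\alpha(v^\lambda+f)$ and $v=J_\beta(u^\sigma+g^\kappa)$.

Taliaferro \cite{T2} studied the corresponding inequalities without forcing. He showed that for $\lambda\sigma<1$ the optimal pointwise bounds are given by a solution independent of $x$, and that for $\lambda\sigma\ge1$ bounded solutions vanish. With forcing, solutions in the superlinear range may blow up. The solution of \eqref{sys}, \eqref{ic} lies above every bounded solution of the inequalities
\[
0\le(\partial_t-\Delta)^\alpha u\le v^\lambda+f,\qquad 0\le(\partial_t-\Delta)^\beta v\le u^\sigma+g^\kappa
\]
satisfying \eqref{ic}, and so it is their optimal pointwise bound. The basic question is whether its size is again that of a solution independent of $x$. We prove that for generic data which blow up:
\begin{enumerate}
\item[(i)] for all orders, it is, and there is only one blow-up point (Theorems \ref{thm1} and \ref{thm2});
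\item[(ii)] for $\alpha,\beta\le1$, the singularity has a universal profile (Theorem \ref{thm3});
\item[(iii)] for $\alpha+\beta$ large, the rescaled solution oscillates forever (Theorem \ref{thm4}).
\end{enumerate}

Apart from results for symmetric or monotone solutions, known blow-up rate estimates require subcritical exponents. For $(\partial_t-\Delta)^su=u^p$ with $0<s<1$, Ferreira and de Pablo \cite{FP} found the Fujita exponent and obtained rate estimates. Sire, Wei, Wu and Ye \cite{SWWY} proved theorems of Giga--Kohn type up to the Sobolev exponent, assuming the self-similar bound. Guo, Ouyang and Xie \cite{GOX} proved universal bounds below that exponent, extending Quittner's theorem \cite{Q} for $s=1$. For the system with $\alpha=\beta=1$, which is not a gradient system, Guo, Peng, Wang and Yuan \cite{GPWY} obtained the self-similar rate below the Sobolev hyperbola when $\min\{\lambda,\sigma\}\le2$. For large exponents faster blow-up occurs even for $u_t-\Delta u=u^p$ \cite{HV2}, so one cannot expect a result for all exponents and all data.

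As for profiles, Herrero and Vel\'azquez \cite{HV1} proved that single point blow-up with the logarithmic profile is generic for $u_t-u_{xx}=u^p$. This profile was constructed in \cite{BK,MZ} and shown to be stable in \cite{MZ}. Matano and Merle \cite{MM} studied generic blow-up of radial solutions with supercritical $p$. Ghoul, Nguyen and Zaag \cite{GNZ} constructed a stable profile for the system with $\alpha=\beta=1$ and $\lambda,\sigma>1$. We are not aware of a published genericity theorem for \eqref{sys}, or of a construction of its profile for general fractional orders.

The comparison with ordinary differential equations and the energy, on which the classical theory relies, are not available here. We use instead that the solution is a convex function of the data. Together with translation invariance, this makes the largest amplitude which survives until time $t$ the reciprocal of a semiconvex function of $t$. Where that function has positive slope, the solution lies below an average of translates of a slightly larger solution, and such averages obey a universal bound. The same argument makes every blow-up limit convex in time. We then prove a Liouville theorem for such limits which holds for all orders and exponents.

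Monotone families of data were used to study blow-up by Baras and Cohen \cite{BC}, and to prove generic regularity in, for example, \cite{FRS}. Lemma \ref{small} is an analogue of a theorem of Giga and Kohn \cite{GK}, and Lemma \ref{touch} is a simple form of the smooth variational principle \cite{BP}. Our mode analysis adapts \cite{FK,FL,BK} to equations with memory. That Hermite polynomials diagonalize the fully fractional operator in similarity variables was observed in \cite{SWWY}.

\section{Statement of Results}\label{sec2}

We assume \eqref{par} throughout. Let
\[
a=\frac{\alpha+\beta\lambda}{\lambda\sigma-1},\qquad b=\frac{\beta+\alpha\sigma}{\lambda\sigma-1},
\]
so that $\lambda b=a+\alpha$ and $\sigma a=b+\beta$, and define $A,B>0$ by
\[
B^\lambda=\frac{\Gamma(a+\alpha)}{\Gamma(a)}A,\qquad A^\sigma=\frac{\Gamma(b+\beta)}{\Gamma(b)}B.
\]
Then $(A(T-t)^{-a},B(T-t)^{-b})$ solves \eqref{sys} with $f=g=0$.

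Let $\cD$ be the set of pairs $d=(f,g)$ of nonnegative $C^2$ functions on $\R^n\times\R$ which vanish for $t\le0$ and which, with their derivatives up to order two, tend to zero at infinity. With the $C^2$ norm, $\cD$ is a complete separable metric space. For $d\in\cD$, problem \eqref{sys}, \eqref{ic} has a unique maximal solution $(u,v)$ which is bounded on $\R^n\times(-\infty,t]$ for each $t<T=T(d)\le\infty$. Let
\[
\cB=\{d\in\cD:T(d)<\infty\}.
\]
By Lemma \ref{kaplan}, $\cB$ contains all large multiples of every $d\ne0$. For $d\in\cB$, the blow-up set $\Sigma(d)$ consists of the points $x_0$ such that $u+v$ is unbounded near $(x_0,T)$.

Our first theorem gives the blow-up rate.

\begin{thm}\label{thm1}
There is a set $\cG\subset\cB$, open in $\cD$, with the following properties.
\begin{enumerate}
\item[(i)] For every $d\in\cD$ the set $\{\mu>0:\mu d\in\cB\setminus\cG\}$ has zero $\frac12$-dimensional Hausdorff measure. In particular $\cG$ is dense in $\cB$.
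\item[(ii)] $T$ is locally Lipschitz on $\cG$. If $d\in\cG$ then $\Sigma(d)$ is nonempty and compact, and there are $c,C>0$ such that for $x_0\in\Sigma(d)$ and $t$ near $T$
\begin{gather*}
c(T-t)^{-a}\le u(x_0,t)\le\|u(\cdot,t)\|_\infty\le C(T-t)^{-a},\\
c(T-t)^{-b}\le v(x_0,t)\le\|v(\cdot,t)\|_\infty\le C(T-t)^{-b}.
\end{gather*}
\item[(iii)] If $d\in\cG$ and $R>0$, then the oscillations of $(T-t)^au(\cdot,t)$ and $(T-t)^bv(\cdot,t)$ over balls of radius $R\sqrt{T-t}$ tend uniformly to zero as $t\to T$.
\end{enumerate}
\end{thm}

The next theorem also holds for all orders.

\begin{thm}\label{thm2}
The set $\cG_1$ of $d\in\cG$ for which $\Sigma(d)$ is a single point is a dense $G_\delta$ subset of $\cG$.
\end{thm}

The finer behavior depends on the orders through the function
\begin{equation}\label{Khat}
\widehat K(\zeta)=\lambda\sigma\,\frac{\Gamma(a+\alpha)\Gamma(a+\zeta)}{\Gamma(a)\Gamma(a+\alpha+\zeta)}\,
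\frac{\Gamma(b+\beta)\Gamma(b+\zeta)}{\Gamma(b)\Gamma(b+\beta+\zeta)},
\end{equation}
which satisfies $\widehat K(1)=1$. Put $D=-\widehat K'(1)$ and $\Lambda=D/(4(\alpha+\beta))$, that is,
\[
\Lambda=\frac1{4(\alpha+\beta)}\left[\frac{\Gamma'}{\Gamma}(a+\alpha+1)-\frac{\Gamma'}{\Gamma}(a+1)+\frac{\Gamma'}{\Gamma}(b+\beta+1)-\frac{\Gamma'}{\Gamma}(b+1)\right].
\]

\begin{thm}\label{thm3}
Suppose $\alpha,\beta\le1$. Then for every $d\in\cG$
\begin{equation}\label{exact}
(T-t)^a\|u(\cdot,t)\|_\infty\to A,\qquad (T-t)^b\|v(\cdot,t)\|_\infty\to B\qquad\text{as }t\to T.
\end{equation}
Moreover there is an open dense subset $\cG_0$ of $\cG$ such that each $d\in\cG_0$ has exactly one blow-up point $x_0$, and
\begin{equation}\label{profile}
\Theta^au(x,t)\to A,\qquad\Theta^bv(x,t)\to B\qquad\text{as }(x,t)\to(x_0,T),\ t<T,
\end{equation}
where
\[
\Theta=\Theta(x,t)=T-t+\frac{\Lambda|x-x_0|^2}{\bigl|\log(T-t+|x-x_0|^2)\bigr|}.
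\]
\end{thm}

No relation between $|x-x_0|$ and $T-t$ is assumed in \eqref{profile}, so it includes the final profile at time $T$. When $\alpha=\beta=1$ it is the profile of \cite{GNZ}.

By our last theorem, some restriction on the orders in Theorem \ref{thm3} is necessary.

\begin{thm}\label{thm4}
Suppose the equation $\widehat K(\zeta)=1$ has a nonreal root with $\operatorname{Re}\zeta>1/2$. For fixed $\lambda$ and $\sigma$ this holds whenever $\alpha+\beta$ is large enough. Then for all $d$ in a residual subset of $\cG$ we have $\Sigma(d)=\{x_0\}$ and
\[
0<\liminf_{t\to T}\,(T-t)^au(x_0,t)<\limsup_{t\to T}\,(T-t)^au(x_0,t)<\infty.
\]
\end{thm}

Particular oscillating solutions of ordinary differential equations of high order were found by Kozlov \cite{Ko}.

\begin{rem}\label{scalar}
The four theorems hold, with the same proofs, when $\cD$ is replaced by its subset $\{g=0\}$. Taking $\sigma=1$ and $\alpha=\beta=\gamma/2$, we obtain them for the single equation
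\[
(\partial_t-\Delta)^\gamma v=v^\lambda+f,\qquad\lambda>1.
\]
Theorem \ref{thm3} then covers $0<\gamma\le2$, with
\[
b=\frac{\gamma}{\lambda-1},\qquad B^{\lambda-1}=\frac{\Gamma(b+\gamma)}{\Gamma(b)},\qquad
\Lambda=\frac1{4\gamma}\left[\frac{\Gamma'}{\Gamma}(b+\gamma+1)-\frac{\Gamma'}{\Gamma}(b+1)\right].
\]
For $\gamma=1$ this is the classical value $\Lambda=(\lambda-1)/4\lambda$.
\end{rem}

Genericity always refers to the forcing terms. We do not determine when $\cG=\cB$, nor the generic profile for orders covered by neither Theorem \ref{thm3} nor Theorem \ref{thm4}.

\section{$J_\alpha$ version of the problem}\label{sec3}

From now on $\theta=\lambda\sigma$ and $\tau=T-t$.

\subsection*{Convexity}
Let $\cE$ be the space of bounded measurable pairs $d=(f,g)$, of either sign, which vanish for $t\le-2$, with the supremum norm. Let $\one\in\cE$ be the pair with both components $\chi_{\{t>-1\}}$. For $u\ge0$ set
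\[
\cN(u,d)=J_\alpha(v^\lambda+f_+),\quad\text{where } v=J_\beta(u^\sigma+g_+^\kappa),
\]
and $\cN(u)=\cN(u,0)$. Our problem is $u=\cN(u,d)$.

At each point, $V(u):=(J_\beta|u|^\sigma)^{1/\sigma}$ is a seminorm of $u$, and $(J_\beta g_+^\kappa)^{1/\kappa}$ is sublinear in $g$. Also $v^\lambda$ is the power $\kappa\lambda\ge1$ of the $\ell^\kappa$ norm of the vector
\[
\bigl(V(u)^{\sigma/\kappa},\,(J_\beta g_+^\kappa)^{1/\kappa}\bigr),
\]
and $\sigma\ge\kappa$. Hence \emph{$\cN$ is nondecreasing and jointly convex, even when $\lambda<1$}. For bounded arguments on bounded time intervals it follows that
\[
\cN(u,d)-\cN(u',d')\le C\|d-d'\|_\infty+CJ_\alpha V((u-u')_+).
\]
Note that $J_\alpha V(e^{\mu t})=o(1)e^{\mu t}$ as $\mu\to\infty$. So, after truncating $u$ at a fixed height, $\cN$ is a contraction in the norm $\sup e^{-\mu t}|u|$ for large $\mu$.

Let $u_d:\R^n\times\R\to[0,\infty]$ be the increasing limit of the iterates of $\cN(\cdot,d)$ starting from $0$. Let $T(d)$ be the supremum of the times up to which $u_d$ is bounded. The preceding remarks give the following properties.
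\begin{enumerate}
\item[(P1)] Before $T(d)$, $u_d$ is the unique bounded solution and lies above every bounded subsolution vanishing for $t\le-2$. If $T(d)<\infty$ then $u_d$ is unbounded on $\{t<T(d)\}$.
\item[(P2)] Let $t_1<T(d)$. If $d'\to d$ in $\cE$, then eventually $t_1<T(d')$, and $u_{d'}\to u_d$ uniformly for $t\le t_1$. If $d\in\cD$, then $u_d\to0$ as $|x|\to\infty$, uniformly for $t\le t_1$.
\item[(P3)] The map $d\mapsto u_d$ is nondecreasing and convex and commutes with translations.
\end{enumerate}

The linearization at a solution $(u,v)$ is the positive operator
\[
\cL W=\theta J_\alpha\bigl[v^{\lambda-1}J_\beta(u^{\sigma-1}W)\bigr],
\]
where the bracket is taken to be zero where $v=0$. By H\"older's inequality and convexity,
\begin{equation}\label{holder}
|v^{\lambda-1}J_\beta(u^{\sigma-1}W)|\le v^{\lambda-1/\sigma}V(W),\qquad
\cN(u',d)\ge\cN(u,d)+\cL(u'-u).
\end{equation}
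The same contraction argument gives a comparison principle: if $F\le\cL F$, and $F_+$ vanishes in the far past and is bounded up to each $t_1<T$, then $F\le0$. In particular, if $d\in\cD$, $(\varphi,0)\in\cE$ and $W$ solves $W=J_\alpha\varphi+\cL W$ with zero past, then
\begin{equation}\label{tangent}
u_{d+(\varphi,0)}\ge u_d+W
\end{equation}
as long as both solutions are bounded.

\subsection*{Similarity variables}
Suppose $u=\phi_1+J_\alpha v^\lambda$ and $v=\phi_2+J_\beta u^\sigma$ for $t<T$, with $\phi_i\ge0$. Given $x_0$, let
\[
y=\frac{x-x_0}{\sqrt\tau},\qquad s=-\log\tau\in\R,\qquad w=\frac{\tau^au}{A},\qquad\tilde w=\frac{\tau^bv}{B}.
\]
Let
\[
\cP_rF(y)=\int F\bigl(e^{-r/2}y+\sqrt{1-e^{-r}}\,y'\bigr)\Phi_1(y',1)\,dy'
\]
be the Ornstein--Uhlenbeck semigroup. For a kernel or measure $k$ on $[0,\infty)$ write
\[
(k\star F)(s)=\int_0^\infty k(r)\cP_rF(s-r)\,dr,\qquad\widehat k(\zeta)=\int_0^\infty e^{-\zeta r}k(r)\,dr.
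\]
Then $k\star(k'\star F)=(k*k')\star F$. The substitution $T-t'=e^r\tau$ gives
\begin{equation}\label{sim}
w=\psi_1+k_1\star\tilde w^\lambda,\qquad\tilde w=\psi_2+k_2\star w^\sigma,
\end{equation}
where $\psi_1=\tau^a\phi_1/A$, $\psi_2=\tau^b\phi_2/B$, and $k_1,k_2$ are the probability densities
\[
k_1(r)=\frac{\Gamma(a+\alpha)}{\Gamma(a)\Gamma(\alpha)}(1-e^{-r})^{\alpha-1}e^{-ar},\qquad
k_2(r)=\frac{\Gamma(b+\beta)}{\Gamma(b)\Gamma(\beta)}(1-e^{-r})^{\beta-1}e^{-br}.
\]
The transform of $K:=\theta k_1*k_2$ is \eqref{Khat}, and
\begin{equation}\label{kone}
\widehat k_1(1)=\frac a{\lambda b},\qquad\widehat k_2(1)=\frac b{\sigma a},\qquad(\sigma-1)a+(\lambda-1)b=\alpha+\beta.
\end{equation}
Acting on $Z=\tau^aW/A$, the linearization becomes $\cL Z=\theta k_1\star[\tilde w^{\lambda-1}k_2\star(w^{\sigma-1}Z)]$. If $\tilde w$ is bounded, then by \eqref{holder}
\begin{equation}\label{LM}
|\cL Z|\le C\cM Z,\qquad\cM Z:=k_1\star(k_2\star|Z|^\sigma)^{1/\sigma}.
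\end{equation}

Fix $\nu=\frac14\min\{1,a/\theta,b/\sigma\}$. A positive function $\rho(s)$ is \emph{admissible} if $\rho(s-r)\le e^{\nu r}\rho(s)$ for all $r\ge0$. Put $\omega_m=1+|y|^m$ and $\|F\|_m=\sup_y|F|/\omega_m$. We write $F=O_*(\rho)$ if $|F|\le C\rho\,\omega_m$ for some $C$ and $m$. For admissible $\rho$, the operators $k_i\star$ and $\cM$ preserve such bounds.

Finally, $\Pi_j$ is the orthogonal projection in $L^2(\Phi_1(y,1)dy)$ onto the Hermite polynomials of degree $j$, so that $\cP_r\Pi_j=e^{-jr/2}\Pi_j$. For a symmetric matrix $Q$ let $H_Q=Qy\cdot y-2\operatorname{tr}Q$. By diagonalizing $Q$ one checks that
\begin{equation}\label{hermite}
\Pi_2(H_Q^2)=8H_{Q^2},\qquad\Pi_1\bigl(H_Q\,(p\cdot y)\bigr)=4Qp\cdot y\quad\text{for }p\in\R^n.
\end{equation}

\section{Preliminaries}\label{sec4}

This section contains the nonlinear lemmas. The linear estimates they use are proved in Appendix \ref{secA}.

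\begin{lem}\label{kaplan}
Suppose $u\ge0$ is finite and $u\ge\cN(u)$ for $t<t_0+3\ell^2$. Then the mean of $u$ over $B_\ell(x_0)\times(t_0,t_0+\ell^2)$ is at most $C\ell^{-2a}$, where $C=C(n,\alpha,\beta,\lambda,\sigma)$.
\end{lem}

\begin{proof}
We may take $\ell=1$, $x_0=0$, $t_0=0$. Let $M$ be the mean, and let $m_j$ be the infimum of $u$ over $B_1\times(2-2^{-j},3)$. By Jensen's inequality $J_\beta u^\sigma\ge cM^\sigma$ in $B_1\times(\frac54,3)$, and so $m_1\ge cM^\theta$. Integrating over time intervals of length $2^{-j-2}$ in both $J_\beta$ and $J_\alpha$ gives $m_{j+1}\ge c2^{-j(\alpha+\beta\lambda)}m_j^\theta$. Thus $p_j=2^{-ja}m_j$ satisfies $p_{j+1}\ge cp_j^\theta$. If $M$ were large, then $p_j\to\infty$ and $u=\infty$ in $B_1\times(2,3)$.
\end{proof}

By (P2) and (P3), $\{d\in\cE:T(d)>t\}$ is an open convex neighborhood of $0$. Its gauge
\[
N_t(d)=\inf\{\mu>0:T(d/\mu)>t\}
\]
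is therefore sublinear and Lipschitz on $\cE$, and $N_t(d)<1$ if and only if $T(d)>t$. It is nondecreasing in $t$.

For $d\in\cD$ and $|h|\le1$ let $d_h=d(\cdot,\cdot+h)$. Then $N_t(d_h)=N_{t+h}(d)$ and $\|d-\frac12(d_h+d_{-h})\|_\infty\le Ch^2$. Hence
\begin{equation}\label{semi}
N_t(d)\le\tfrac12\bigl(N_{t+h}(d)+N_{t-h}(d)\bigr)+Ch^2,
\end{equation}
with $C$ uniform for $t$ and $\|d\|_{C^2}$ bounded. So $t\mapsto N_t(d)$ is locally semiconvex, hence locally Lipschitz, and $T(d)$ is the first time at which it equals $1$. Writing $\partial_t^-$ for the left derivative, we define
\[
\cG=\{d\in\cB:\partial_t^-N_t(d)>0\text{ at }t=T(d)\}.
\]

\begin{lem}\label{good}
The set $\cG$ is open and satisfies Theorem \ref{thm1}(i). Each $d_0\in\cG$ has a neighborhood $\cO\subset\cG$ on which $T$ is Lipschitz and on which
\begin{equation}\label{slope}
\partial_t^-N_t(d)\ge c>0
\end{equation}
for all $t$ in a fixed open interval containing the closure of $T(\cO)$.
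\end{lem}

\begin{proof}
Let $T_0=T(d_0)$, and let $4c$ be the left derivative at $T_0$. For $t_1<t_2<T_0$ close to $T_0$, the difference quotient of $N_t(d_0)$ over $[t_1,t_2]$ exceeds $3c$. That of $N_t(d)$ then exceeds $2c$ for $d$ near $d_0$. If $t_1$ was chosen close enough to $T_0$, \eqref{semi} gives \eqref{slope} on $(t_2,2T_0-t_2)$. Since $N_t$ is Lipschitz in $d$, the assertions about $\cO$ follow.

Now fix $d\in\cD$ and put $F(t)=N_t(d)$. If $\mu d\in\cB\setminus\cG$, then $1/\mu=F(t)$ at a point where $\partial_t^-F=0$. Let $E$ be the set of such points in a compact interval. It is closed, because $\partial_t^-F$ is nonnegative and lower semicontinuous. Let $I_1,I_2,\dots$ be the bounded components of $\R\setminus E$. Semiconvexity at the right endpoint of $I_j$ gives $|F(I_j)|\le C|I_j|^2$.

Removing $I_1,\dots,I_k$ from the convex hull of $E$ leaves finitely many intervals $J$ which cover $E$. Since $F'=0$ almost everywhere on $E$,
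\[
\sum_J|F(J)|^{1/2}\le C\sum_J\Bigl(\sum_{I_j\subset J}|I_j|^2\Bigr)^{1/2}\le C\sum_{j>k}|I_j|\to0.
\]
So $F(E)$ has zero $\frac12$-dimensional measure.
\end{proof}

From now on $\cO$ denotes a sufficiently small neighborhood of this kind.

\begin{lem}\label{rate}
There is $C$ such that for all $d\in\cO$ and $t<T=T(d)$
\begin{equation}\label{typeI}
u\le C\tau^{-a},\qquad v\le C\tau^{-b},
\end{equation}
and, for $\tau\le1/C$ and $0<h\le\tau/2$,
\begin{equation}\label{tconv}
u(x,t+h)+u(x,t-h)-2u(x,t)\ge-Ch^2\tau^{-a-1}.
\end{equation}
\end{lem}

\begin{proof}
By (P2) we may assume $\tau$ is small. By \eqref{slope}, $N_{T-\tau/2}(d)\le1-c\tau/2$. Hence, for a small fixed $c_1$, the datum $\bar d=d+2c_1\tau\one$ has $T(\bar d)>t+\tau/2$. By Taylor's theorem there is $c_2\in(0,\frac16)$ such that
\[
d+c_1\tau\one\le\tfrac12\sum_\pm\bar d(\cdot\pm x',\cdot+h)\qquad\text{for }|x'|^2\le c_2\tau,\ 0\le h\le c_2\tau.
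\]
By (P3), $u_{d+c_1\tau\one}(x,t)\le\frac12\sum_\pm u_{\bar d}(x\pm x',t+h)$. Averaging over $(x',h)$ and applying Lemma \ref{kaplan} to $u_{\bar d}$, we get
\[
u_{d+c_1\tau\one}(x,t)\le C\tau^{-a}.
\]
This gives the bound for $u$, and the bound for $v$ follows from its equation. By convexity it also gives
\[
u_{d+\eps\one}(x,t)\le u_d(x,t)+C\eps\tau^{-a-1}\qquad\text{for }0\le\eps\le c_1\tau.
\]
Finally $d\le\frac12\sum_\pm(d+Ch^2\one)(\cdot,\cdot\pm h)$. Hence $u_d(x,t)\le\frac12\sum_\pm u_{d+Ch^2\one}(x,t\pm h)$, and \eqref{tconv} follows.
\end{proof}

Given $d_j\in\cO$, $x_j\in\R^n$ and $\ell_j\to0$, consider
\begin{equation}\label{resc}
u_j(x,t)=\ell_j^{2a}u_{d_j}(x_j+\ell_jx,\,T(d_j)+\ell_j^2t),\qquad t<0,
\end{equation}
and the analogous $v_j$. By \eqref{typeI} and Lemma \ref{reg}, a subsequence converges locally uniformly. We call its limit a \emph{blow-up limit}. The forcing terms and the right side of \eqref{tconv} disappear in the limit. So every blow-up limit belongs, for a fixed $C_0$, to the class $\cK$ of continuous functions on $\R^n\times(-\infty,0)$ such that
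\[
u=\cN(u),\qquad0\le u\le C_0|t|^{-a},\qquad u\text{ is convex in }t.
\]

\begin{lem}\label{liouville}
Every $u\in\cK$ is independent of $x$. Either $u\equiv0$, or $u$ is positive, smooth and increasing.
\end{lem}

\begin{proof}
If $u$ vanishes at a point, then it vanishes at all earlier times, and so everywhere by uniqueness. Otherwise $u$ and $v=J_\beta u^\sigma$ are positive, and they are smooth by repeated use of Lemma \ref{reg}. Since $u$ is convex in $t$ and tends to zero as $t\to-\infty$, we have $u_t>0$.

Fix $\eps>0$ with $\theta(\eps/A)^{1-1/\theta}\le\frac12$. By Lemma \ref{reg}, the set $\cK_\eps=\{u\in\cK:u(0,-1)\ge\eps\}$ is compact in $C^\infty_{\rm loc}$. For $h\in\R^n\setminus\{0\}$ put
\[
u^\pm=u(\cdot\pm h,\cdot),\qquad u_{[h]}=\frac{2u-u^+-u^-}{|h|^2}.
\]
Let $m_*$ be the least nonnegative number such that $u_{[h]}\le m_*u_t$ at $(0,-1)$ for all $u\in\cK_\eps$ and all $h$. It is finite by compactness. By scaling and translation,
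\begin{equation}\label{active}
u_{[h]}\le m_*u_t\quad\text{wherever }u\ge\eps|t|^{-a},\qquad u\in\cK.
\end{equation}

Let $0\ne u\in\cK$, $V=V(u)$ and $V^\pm=V(u^\pm)$. By H\"older's inequality, $V^{1-\sigma}J_\beta(u^{\sigma-1}(u^\pm-u))\le V^\pm-V$. Therefore
\[
u^\pm-u\ge\cL(u^\pm-u)+J_\alpha R^\pm,\qquad R^\pm:=(V^\pm)^\theta-V^\theta-\theta V^{\theta-1}(V^\pm-V)\ge0.
\]
The same inequality for forward time translates, with Fatou's lemma, gives $u_t\ge\cL u_t$. Hence $Y=m_*u_t-u_{[h]}$ satisfies
\begin{equation}\label{Yineq}
Y\ge\cL Y+|h|^{-2}J_\alpha R^+.
\end{equation}

We claim $Y\ge0$. The number $M=\sup|t|^aY_-$ is finite, and two applications of H\"older's inequality give
\[
Y_-\le\cL Y_-\le\theta u^{1-1/\theta}\cN(Y_-)^{1/\theta}\le\theta\bigl(|t|^au/A\bigr)^{1-1/\theta}M|t|^{-a}.
\]
By \eqref{active}, $|t|^au<\eps$ wherever $Y_->0$. So $M\le M/2$, which proves the claim.

Suppose $m_*>0$. Choose $u_j\in\cK_\eps$ and $h_j$ with $Y_j(0,-1)\to0$. The $h_j$ are bounded, because $u_{[h]}(0,-1)=O(|h|^{-2})$. So we may assume $u_j\to u$, $h_j\to h$ and $h_j/|h_j|\to e$. By \eqref{Yineq} and the claim, $|h_j|^{-2}J_\alpha R_j^+(0,-1)\to0$. On compact sets $R_j^+\ge c(V_j^+-V_j)^2$. Hence, for $t<-1$, either $h\ne0$ and $V$ is $h$-periodic, or $h=0$ and $\partial_eV=0$. The function $u=J_\alpha V^\theta$ has the same property for $t\le-1$. Thus $(u_j)_{[h_j]}(0,-1)\to0$, and so $m_*u_t(0,-1)=0$, a contradiction.

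Therefore $m_*=0$. Each $u\in\cK$ is then convex and bounded in $x$, and so independent of $x$.
\end{proof}

\begin{lem}\label{small}
Suppose $u=\phi_1+J_\alpha v^\lambda$ and $v=\phi_2+J_\beta u^\sigma$ for $t<T$, with $\phi_i\ge0$, $0\le u\le C_0\tau^{-a}$ and $0\le v\le C_0\tau^{-b}$. There are $\eps,L,C>0$, depending only on $C_0$ and the parameters, with the following property. If $\phi_1\le\eps\ell^{-2a}$, $\phi_2\le\eps\ell^{-2b}$ and
\begin{equation}\label{window}
\tau^au\le\eps\qquad\text{for }|x-x_0|\le L\ell,\quad\ell^2\le\tau\le L\ell^2,
\end{equation}
then $u\le C\ell^{-2a}$ and $v\le C\ell^{-2b}$ in $B_\ell(x_0)\times(-\infty,T)$.
\end{lem}

\begin{proof}
We may take $\ell=1$. After increasing $L$ by one, it suffices to prove the bounds at $x=x_0$. In \eqref{sim} we have $\psi_1\le C\min\{1,\eps e^{-as}\}$ and $\psi_2\le C\min\{1,\eps e^{-bs}\}$. Since $\nu<a<\lambda b$, it follows that, as $\eps\to0$,
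\[
w\le I+o(1)e^{-\nu s},\qquad I:=Ck_1\star(k_2\star w^\sigma)^\lambda\le C_1\cM w.
\]

Take $m,R$ from Lemma \ref{tail} and let $\rho=\delta e^{-\nu s}$. Suppose $w\le\rho\omega_m$ for $s<s_0$, where $s_0\ge0$. At $s=s_0$ we then have $I\le\frac12\rho\omega_m$ for $|y|\ge R$. For $|y|\le R$ we have $I\le C\rho^\theta\le\frac12\rho$, once $\delta$ is fixed small. For $\eps$ small and $L$ large, $w\le I+\rho/4$ everywhere and $w\le\rho\omega_m$ for $s\le0$. Since $I$ is bounded and continuous, we conclude that $w\le\rho\omega_m$ for all $s$.

Now suppose $w=O_*(e^{-\mu s})$ for $s\ge0$, with $\sigma\mu\ne b$ and $\theta\mu\ne a$. Then \eqref{sim} gives
\[
\tilde w=O_*(e^{-\min\{\sigma\mu,b\}s}),\qquad w=O_*(e^{-\min\{\theta\mu,a\}s}).
\]
Starting from a suitable $\mu\in(0,\nu]$, finitely many steps give $w=O_*(e^{-as})$ and then $\tilde w=O_*(e^{-bs})$. Put $y=0$.
\end{proof}

\begin{lem}\label{set}
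Let $d\in\cO$.
\begin{enumerate}
\item[(i)] $\Sigma(d)$ is nonempty and compact. Every open set containing it contains $\Sigma(d')$ for all $d'$ near $d$.
\item[(ii)] If $x_j\in\Sigma(d_j)$ in \eqref{resc}, then the limit satisfies $\limsup_{t\to0}|t|^au(t)>0$.
\item[(iii)] For each $R$ there is $c>0$ such that, about any $x_0\in\Sigma(d)$, $w,\tilde w\ge c$ for $|y|\le R$ and $s\ge1/c$.
\end{enumerate}
\end{lem}

\begin{proof}
The conditions on $\phi_i$ in Lemma \ref{small} hold for all small $\ell$. For fixed $\ell$, \eqref{window} holds when $|x_0|$ is large, by (P2). So $u$ and $v$ are bounded outside a ball, and hence outside every neighborhood of $\Sigma(d)$. Thus $\Sigma(d)$ is compact, and it is nonempty by (P1).

Let $U\supset\Sigma(d)$ be open. For a small $\ell$, \eqref{window} holds with $\eps/2$ and $2L$ at every $x_0\notin U$, and for all smaller values of $\tau$ as well. By (P2) and the continuity of $T$, \eqref{window} holds there for all $d'$ near $d$. This proves (i).

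If (ii) failed, Lemma \ref{small} would apply to $u_j$ at the origin for large $j$, contradicting $x_j\in\Sigma(d_j)$. Part (iii) follows from (ii), Lemma \ref{liouville} and compactness.
\end{proof}

\begin{lem}\label{ode}
If $\alpha,\beta\le1$, every nonzero $u\in\cK$ equals $A(t_*-t)^{-a}$ for some $t_*\ge0$.
\end{lem}

\begin{proof}
Continue $u=u(t)$ to its maximal interval $(-\infty,t_*)$. It remains smooth. It also remains nondecreasing, by comparison with its translates. Lemma \ref{kaplan} gives $t_*<\infty$ and $u\le C(t_*-t)^{-a}$. In similarity variables about $t_*$ we obtain bounded functions with $w=k_1*\tilde w^\lambda$ and $\tilde w=k_2*w^\sigma$.

Since $\alpha,\beta\le1$, we have $k_i'<0$. For bounded smooth $F$,
\[
(k_i*F)'(s)=\int_0^\infty(F(s)-F(s-r))|k_i'(r)|\,dr.
\]
Hence the bounded function
\[
E=w\tilde w-\frac{\lambda}{\lambda+1}k_1*\tilde w^{\lambda+1}-\frac\sigma{\sigma+1}k_2*w^{\sigma+1}
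\]
satisfies
\[
E'(s)=\int_0^\infty\Bigl(Y_\lambda(\tilde w(s),\tilde w(s-r))|k_1'(r)|+Y_\sigma(w(s),w(s-r))|k_2'(r)|\Bigr)dr,
\]
where $Y_\lambda(p,q)=(p^{\lambda+1}+\lambda q^{\lambda+1})/(\lambda+1)-pq^\lambda$. By Young's inequality $Y_\lambda\ge0$, with equality only if $p=q$.

The functions $w,\tilde w$ are uniformly continuous. By Fatou's lemma, any limit of their translates at $\pm\infty$ is a constant solution, that is, $(0,0)$ or $(1,1)$. Lemma \ref{small} excludes $(0,0)$: at $+\infty$ it would make $u$ bounded, and at $-\infty$ it would give $u\le C\ell^{-2a}$ for arbitrarily large $\ell$. So $E(-\infty)=E(+\infty)$. Therefore $E'\equiv0$ and $w\equiv1$.
\end{proof}

If $\alpha,\beta\le1$, Lemmas \ref{set}(ii) and \ref{ode} show that, as $s\to\infty$,
\begin{equation}\label{unif}
\sup_yw\to1\quad\text{and}\quad w\to1\text{ locally uniformly in }y,
\end{equation}
uniformly for $d\in\cO$ and $x_0\in\Sigma(d)$. The same holds for $\tilde w$. The next lemma gives the rate. Let $z=w-1$ and $\tilde z=\tilde w-1$. Let $\xi_j$ be the modes of $z$ defined in Lemma \ref{modes}, and define the symmetric matrix $Q(s)$ by $\xi_2=-a\Lambda H_Q$.

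\begin{lem}\label{quad}
Suppose $\alpha,\beta\le1$. There is $s_*$ such that, uniformly for $d\in\cO$, $x_0\in\Sigma(d)$ and $s\ge s_*$,
\begin{equation}\label{exp}
\begin{gathered}
Q=O(s^{-1}),\qquad\xi_0,\xi_1=O_*(s^{-2}),\\
z=-a\Lambda H_Q+O_*(s^{-2}),\qquad\tilde z=-b\Lambda H_Q+O_*(s^{-2}).
\end{gathered}
\end{equation}
For each $d$ and $x_0$ there is an orthogonal projection $P$ of $\R^n$ with $sQ=P+O(s^{-1/2})$. If $sQ\ge\frac12I$ at one time $s\ge s_*$, then this holds at all later times and $P=I$.
\end{lem}

\begin{proof}
The functions $w,\tilde w$ are bounded and nonnegative. So Taylor's formula at $1$ for their positive powers holds with global remainder bounds. In particular $|z|\le C_1\cM z+C\min\{1,e^{-\nu s}\}$. Take $R$ from Lemma \ref{tail}, let $\delta=\nu/3$, and put
\[
\rho(s)=\sup_{s'\in\R,\ |y|\le R}e^{-\delta|s-s'|}|z(y,s')|.
\]
Then $\rho,\rho^2,\rho^3$ are admissible, and $\rho\to0$ uniformly by \eqref{unif}. Since $z=-1$ for $t<0$, we have $\rho^3\ge c\min\{1,e^{-\nu s}\}\ge c\psi_i$. Lemma \ref{tail} gives $z=O_*(\rho)$. Hence
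\[
\tilde z=\sigma k_2\star z+O_*(\rho^2),
\]
and $X:=z-K\star z$ satisfies
\begin{equation}\label{X}
X=\frac{\lambda(\lambda-1)}2k_1\star\tilde z^2+\frac{\sigma-1}2K\star z^2+O_*(\rho^3)=O_*(\rho^2).
\end{equation}

The modes $\xi_0,\xi_1$ are bounded, so we may integrate \eqref{modeeq} from $+\infty$ to get $\xi_0,\xi_1=O_*(\rho^2)$. By Lemma \ref{modes},
\begin{equation}\label{zxi}
z=\xi_2+O_*(\rho^2),\qquad Q'=O(\rho^2).
\end{equation}
We may therefore replace $Q(s-r)$ by $Q(s)$ in the convolutions, with an error $O(e^{2\delta r}\rho(s)^2)$. By \eqref{kone} this gives $\tilde z=(b/a)\xi_2+O_*(\rho^2)$ and
\[
\Pi_2X=\frac{\alpha+\beta}{2a}\Pi_2(\xi_2^2)+O_*(\rho^3).
\]
By \eqref{hermite} and the definition of $\Lambda$, equation \eqref{modeeq} becomes
\begin{equation}\label{riccati}
Q'=-Q^2+O(\rho^3).
\end{equation}

Suppose $\rho\le\eps$ on $[s_\eps,\infty)$. For $s,s'\ge s_\eps$ and $|y|\le R$, \eqref{zxi} gives
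\[
|z(y,s')|\le C|Q(s)|+C\eps e^{\delta|s-s'|}\rho(s).
\]
Fixing $\eps$ small, we get $\rho\le C|Q|+Ce^{-\delta s}$. For a large $C_2$, the function $q=\operatorname{tr}Q+C_2e^{-\nu s}$ then satisfies, for large $s$,
\[
q'\le-c(|Q|^2+e^{-\nu s}),\qquad\text{and so}\qquad q'\le-cq^2,\quad|Q'|\le-Cq'.
\]
Since $q$ and $Q$ tend to zero, $|Q|\le Cq\le C/s$. Hence $\rho\le C/s$, which proves \eqref{exp}.

By \eqref{riccati}, each ordered eigenvalue $\mu$ of $sQ$ is bounded and satisfies, almost everywhere,
\[
|s\mu'-\mu+\mu^2|\le C_3/s.
\]
Take $s_*>8C_3$. If $\mu<-4C_3/s$ at some time, then $\mu\to-\infty$, which is impossible. If $\mu>4C_3/s$ at some time, then $\mu$ reaches $[\frac12,\infty)$ and stays there. From then on $s|\mu-1|'\le-\frac12|\mu-1|+C_3/s$, and so $\mu=1+O(s^{-1/2})$. In the remaining case $\mu=O(1/s)$.

Finally, $(sQ)'$ is the sum of a matrix commuting with $Q$ and a term $O(s^{-2})$. So the spectral projection for the eigenvalues near $1$ has derivative $O(s^{-2})$. Its limit is $P$.
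\end{proof}

We now introduce the perturbations used in the density proofs. Fix a nonzero function $0\le\varphi\in C_c^\infty(\R^n\times(-1,0))$, radial in $x$. Given $T$, a \emph{bump} is a function
\[
A\ell^{-2a-2\alpha}\varphi\Bigl(\frac{x-\bar x}\ell,\frac{t-T}{\ell^2}\Bigr),\qquad\bar x\in\mathbb Q^n,\quad\ell\in\mathbb Q\cap(0,\sqrt T).
\]

\begin{rem}\label{bump}
In similarity variables about $x_0$, the linearized solution generated by a bump solves $Z=\cL Z+S$, where
\[
S(y,s)=S_0(y-e^{(s-s_1)/2}\eta,\,s-s_1),\qquad s_1=-2\log\ell,\qquad\eta=(\bar x-x_0)/\ell,
\]
and $S_0(y,s)=e^{-as}(J_\alpha\varphi)(e^{-s/2}y,-e^{-s})$. Both $Z$ and $S$ are nonnegative and vanish for $s\le s_1$, and $S\le Ce^{-a(s-s_1)}$. By Fubini's theorem, for $\operatorname{Re}\zeta>0$,
\[
F_\zeta(\eta):=\int e^{-\zeta(s-s_1)}\Pi_0S\,ds=\frac{\Gamma(a+\zeta)}{\Gamma(a+\alpha+\zeta)}\int_{-1}^0|t|^{a+\alpha+\zeta-1}\bigl(e^{|t|\Delta}\varphi(\cdot,t)\bigr)(\eta)\,dt.
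\]
Thus $F_1$ is positive, smooth and radial, and tends to zero at infinity. Differentiating in $\eta$ and using $\Pi_1S=(\Pi_0\nabla S)\cdot y$, we get
\[
\int e^{-(s-s_1)/2}\Pi_1S\,ds=-\nabla F_1(\eta)\cdot y.
\]
\end{rem}

\begin{lem}\label{touch}
There is a dense subset $\cG_*$ of $\cG$ with the following property. Let $d\in\cG_*$, and let $\varphi_1,\varphi_2$ be distinct bumps for $T=T(d)$. Then there is a unit vector $(\gamma_1,\gamma_2)$ such that, for small $|\eps|$, the datum $d^\eps=d+\eps(\gamma_1\varphi_1+\gamma_2\varphi_2,0)$ lies in $\cG$ and
\begin{equation}\label{second}
T(d^\eps)\ge T-C\eps^2.
\end{equation}
If $Z_i$ is the linearized solution generated by $\varphi_i$, then
\begin{equation}\label{slow}
Z:=\gamma_1Z_1+\gamma_2Z_2\quad\text{satisfies}\quad|Z|\le Ce^{s/2}.
\end{equation}
The constants depend on the bumps.
\end{lem}

\begin{proof}
Let $d_0=(f_0,g_0)\in\cG$ with $f_0>0$ for $t>0$; such data are dense in $\cG$. Enumerate the bumps $\varphi_j$ for $T=T(d_0)$. Given $\delta>0$, choose $\delta_j>0$ with $\sum\delta_j\|\varphi_j\|_{C^2}\le\delta$ and $\sum\delta_j\varphi_j\le f_0/2$. For $p$ in the closed unit ball of the Hilbert space of square summable sequences, let
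\[
d(p)=d_0+\Bigl(\sum p_j\delta_j\varphi_j,\,0\Bigr).
\]

The function $N_T(d(p))-|p|^2$ is weakly upper semicontinuous, so it has a maximum point $p^*$. Comparison with $p=0$ gives $|p^*|^2\le C\delta<1$. Put $d=d(p^*)/N_T(d(p^*))$. This datum is within $C\delta$ of $d_0$, and $T(d)=T$ by \eqref{slope}.

Given two indices, choose a nonzero $q\perp p^*$ supported on them. By maximality,
\[
N_T(d(p^*+\eps q))\le N_T(d(p^*))+\eps^2|q|^2.
\]
After normalization this reads $N_T(d^\eps)\le1+C\eps^2$, and \eqref{second} follows from \eqref{slope}. Finally, by \eqref{tangent} and \eqref{typeI},
\[
\eps A\tau^{-a}Z\le u_{d^\eps}\le C(\tau-C\eps^2)^{-a}.
\]
Taking $\eps=\pm c\sqrt\tau$ gives \eqref{slow}.
\end{proof}

\section{Proofs of results}\label{sec5}

\begin{proof}[Proof of Theorem \ref{thm1}]
Openness, part (i) and the Lipschitz continuity of $T$ are in Lemma \ref{good}. The rest of (ii) follows from Lemmas \ref{rate} and \ref{set}. If (iii) failed, some blow-up limit would depend on $x$, contradicting Lemma \ref{liouville}.
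\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Lemma \ref{set}(i), the sets $\{d\in\cG:\operatorname{diam}\Sigma(d)<1/j\}$ are open. So it suffices to show $\cG_*\subset\cG_1$.

Suppose $d\in\cG_*$ has blow-up points $x_1\ne x_2$. Take bumps of the same small radius $\ell$ with $|\bar x_i-x_i|\le\ell$. Interchanging the points and changing sign if necessary, we may assume $\gamma_1\ge|\gamma_2|$. We use similarity variables about $x_1$ and construct a supersolution of the linearized equation. The constants in this construction do not depend on $\ell$.

Take $m,R$ from Lemma \ref{tail} for the constant in \eqref{LM}. Let $s_2=s_1+L_0$, where $L_0$ is so large that $S_0>0$ for $s\ge L_0$. Put $\rho=\min\{1,e^{\mu(s-s_2)}\}$. If $\mu$ is large, then $\cL(\rho\omega_m)\le C\widehat k_1(\mu)\rho\omega_m\le\frac12\rho\omega_m$ for $s<s_2$. Together with Lemma \ref{tail}, this gives
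\[
(1-\cL)(\rho\omega_m)\ge\tfrac12\rho\omega_m-C\chi_{\{|y|\le R,\ s\ge s_2\}}.
\]
Next, $\cL w=\theta k_1\star(\tilde w^\lambda-\tilde w^{\lambda-1}\psi_2)$ and $\tilde w^{\lambda-1}\psi_2\le C\psi_2^{\min\{1,\lambda\}}$. So $\cL w\ge\theta w-Ce^{-\nu s}$. By \eqref{LM}, the function $w_2=w\chi_{\{s\ge s_2\}}$ therefore satisfies
\[
(\cL-1)w_2\ge(\theta-1)w-Ce^{-\nu(s-s_2)}\qquad\text{for }s\ge s_2.
\]
By Lemma \ref{set}(iii), we can choose $C_1$, and then $C_2$ and $L$, so that
\[
(1-\cL)(\rho\omega_m-C_1w_2)\ge\tfrac14\rho\omega_m-C_2\chi_{\{|y|\le L,\ s_2\le s\le s_2+L\}}.
\]
The source $S_1$ of the first bump is bounded below on the last set. Hence, for a large $C_3$,
\[
\Psi:=\rho\omega_m-C_1w_2+C_3Z_1\quad\text{satisfies}\quad(1-\cL)\Psi\ge\tfrac14\rho\omega_m.
\]

We use this supersolution twice. First, by Remark \ref{bump}, $\sup S_2/(\rho\omega_m)\to0$ as $\ell\to0$, because $|\bar x_2-x_1|/\ell\to\infty$. By comparison we can fix $\ell$ so small that
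\begin{equation}\label{far}
Z_2\le\tfrac12Z_1+\omega_m.
\end{equation}

Second, for $0<h<1$ let $u^h=u(\cdot,\cdot-h)$, which has datum $d_{-h}$. By \eqref{typeI},
\[
|\cN(u^h,d)-\cN(u^h,d_{-h})|\le ChJ_\alpha\bigl(\chi_{\{t>0\}}\tau^{-b(\lambda-1)_+}\bigr)\le Ch\tau^{-a}.
\]
So by \eqref{holder}, $Z^h=\tau^a(u-u^h)/(Ah)$ satisfies $Z^h\le\cL Z^h+C\chi_{\{t>0\}}$. Comparison with a multiple of $\Psi$ gives $Z^h\le C(Z_1+\omega_m)$, where $C$ depends on $\ell$ but not on $h$. Now take $y=0$ and $h=M\tau$, with $M$ large and fixed. By \eqref{typeI} and Lemma \ref{set}(iii), $Z^h(0,s)\ge ce^s$ for large $s$. Hence $Z_1(0,s)\ge ce^s$ for large $s$.

By \eqref{far}, $Z(0,s)\ge\gamma_1(\frac12Z_1(0,s)-1)$. This contradicts \eqref{slow}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
The limits \eqref{exact} are contained in \eqref{unif}. Let $\cG_0$ be the set of $d\in\cG_1$ for which $P=I$ in Lemma \ref{quad}.

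\medskip\noindent\emph{Step 1: $\cG_0$ is open.}
Let $d\in\cG_0$, and fix $s_0\ge s_*$ with $s_0Q(s_0)\ge\frac34I$. As $d'\to d$, the blow-up points of $d'$ tend to that of $d$, by Lemma \ref{set}(i). Their matrices $Q(s_0)$ converge, by (P2). So for $d'$ near $d$, every blow-up point has $sQ\ge\frac12I$ for $s\ge s_0$, and $P=I$.

Suppose $d'$ had two blow-up points, at distance $e^{-s/2}$. Then $s$ is as large as we please. Writing \eqref{exp} about both points gives
\[
H_{Q_2}(y)=H_{Q_1}(y+e)+O(s^{-2})\qquad\text{for }|y|\le1,
\]
with a unit vector $e$. The odd part of this identity gives $Q_1e=O(s^{-2})$, contradicting $sQ_1\ge\frac12I$.

\medskip\noindent\emph{Step 2: $\cG_*\subset\cG_0$.}
Let $d\in\cG_*$. We know that $\Sigma(d)=\{x_0\}$. Take two bumps of the same small radius $\ell$, with positions $\eta_1,\eta_2$ as in Remark \ref{bump}. Let $Z$ be as in \eqref{slow}, and let $S=\gamma_1S_1+\gamma_2S_2$.

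We first improve \eqref{slow}. Use \eqref{tangent} and \eqref{second} with $\eps=\pm\delta\sqrt\tau$, and apply \eqref{unif} to both $d$ and $d^\eps$. This gives, locally uniformly in $y$,
\[
\delta e^{-s/2}|Z|\le(1-C\delta^2)^{-a}-1+o(1)\qquad\text{as }s\to\infty.
\]
Since $\delta$ is arbitrary,
\begin{equation}\label{slower}
Z=o(e^{s/2})\quad\text{locally uniformly in }y.
\end{equation}

In the rest of this step $s\ge s_1$, and the constants do not depend on the bumps. Let $E=e^{(s-s_1)/2}$ and
\[
M=1+\sup_{|y|\le R,\ s\ge s_1}|Z|/E<\infty,\qquad\eps(s)=M/s+e^{-(s-s_1)/4},
\]
with $R$ from Lemma \ref{tail}. All the weights below are nondecreasing for $s\ge s_1$, so they have admissible extensions. By Lemma \ref{tail}, $Z=O_*(ME)$.

Expanding $\cL$ and using \eqref{exp}, we find
\begin{equation}\label{Lexp}
\cL Z-K\star Z=\theta(\lambda-1)k_1\star(\tilde z\,k_2\star Z)+(\sigma-1)K\star(zZ)+O_*(MEs^{-2}).
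\end{equation}
Here we use Taylor's formula where $\tilde w\ge\frac12$. Where $\tilde w<\frac12$ we use \eqref{holder} and $1\le4\tilde z^2$. In particular $X:=Z-K\star Z=S+O_*(ME/s)$.

Now let $\xi_j$ denote the modes of $Z$; they vanish for $s\le s_1$. Integrating \eqref{modeeq} for $\xi_0$ from $+\infty$ gives $\xi_0=O(\eps E)$. Since $\xi_0(s_1)=0$, it also gives
\begin{equation}\label{cond0}
\gamma_1F_1(\eta_1)+\gamma_2F_1(\eta_2)=O(M/s_1).
\end{equation}
Integrating from $s_1$ gives $\xi_2=O_*(\eps E)$. Write $\xi_1=E\,p(s)\cdot y$. By Lemma \ref{modes},
\[
Z=E\,p\cdot y+O_*(\eps E),\qquad p=O(M),\qquad p'=O(\eps).
\]

Insert this in \eqref{Lexp}, together with
\[
z=-a\Lambda H_P/s+O_*(s^{-3/2}),\qquad\tilde z=-b\Lambda H_P/s+O_*(s^{-3/2}).
\]
In the convolutions we freeze $p$ and $1/s$, using $|p(s-r)-p(s)|\le Ce^{r/2}\eps(s)$ and $|(s-r)^{-1}-s^{-1}|\le C(1+r)^2s^{-2}$ for $s-r\ge s_1$. By \eqref{kone} and \eqref{hermite}, the projection $\Pi_1$ of \eqref{Lexp} equals
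\[
-4(\alpha+\beta)\Lambda\frac Es\,Pp\cdot y+O_*\bigl((Ms^{-3/2}+\eps/s)E\bigr).
\]
Since $4(\alpha+\beta)\Lambda=D$, equation \eqref{modeeq} becomes
\begin{equation}\label{dipole}
p'=-\frac{Pp}s+\frac{\Pi_0\nabla S}{DE}+O\bigl(Ms^{-3/2}+s^{-1}e^{-(s-s_1)/4}\bigr).
\end{equation}
As $P\ge0$, we get $|p|\le C+CMs_1^{-1/2}$. Hence $M\le C+CMs_1^{-1/2}$, and so $M\le C$ for small $\ell$.

Suppose $Pe=0$ for a unit vector $e$. We have $p(s_1)=0$, and $p(s)\to0$ by \eqref{slower}. Integrating the $e$-component of \eqref{dipole} and using Remark \ref{bump}, we get
\begin{equation}\label{cond1}
\gamma_1\partial_eF_1(\eta_1)+\gamma_2\partial_eF_1(\eta_2)=O(s_1^{-1/2}).
\end{equation}
Let $\ell\to0$, with $\eta_1\to0$ and with $\eta_2$ tending to a point where $\partial_eF_1\ne0$. Since $\nabla F_1(0)=0$ and $F_1(0)>0$, \eqref{cond1} and \eqref{cond0} force $(\gamma_1,\gamma_2)\to0$. This is impossible for unit vectors. So $P=I$, and $\cG_0$ is dense.

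\medskip\noindent\emph{Step 3: an expansion valid for $|y|$ of order $\sqrt s$.}
Let $d\in\cG_0$, and let $\xi_j$ again be the modes of $z$. We claim
\begin{equation}\label{cubic}
w=1-a\Lambda\frac{|y|^2}s+O\Bigl(\frac1s+\frac{|y|^3}{s^{3/2}}\Bigr)\qquad\text{for all }y\text{ and large }s.
\end{equation}

By Jensen's inequality, $w\ge k_1\star(k_2\star w)^\theta\ge1+K\star z$. Thus $-z\le K\star(-z)$. Let $q=|y|^2-|y|+1$. We have
\[
K\star q\le|y|^2-\widehat K(\tfrac12)|y|+C,\qquad
K\star(e^{-\nu s}\omega_3)\le e^{-\nu s}\bigl(\widehat K(\tfrac32-\nu)|y|^3+C\omega_2\bigr),
\]
and $\widehat K(\frac12)>1>\widehat K(\frac32-\nu)$. So, given a large $s_0$, the function
\[
\Psi=C_1q/s_0+e^{-\nu(s-s_0/2)}\omega_3
\]
satisfies $\Psi\ge K\star\Psi$ outside a fixed ball. It dominates $-z$ for $s\le s_0/2$, because $-z\le1$. For large $C_1$ it also dominates $-z$ in that ball for $s\ge s_0/2$, by \eqref{exp}. Hence $(-z-\Psi)_+\le K\star(-z-\Psi)_+$, and so $-z\le\Psi$. Taking $s=s_0$ and using $z_-\le1$, we get $z_-\le C\omega_2/s$. Therefore $z_-^2\le Cs^{-3/2}\omega_3$.

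On the other side, $\xi_2\le C/s$ because $Q\ge0$, and $\sup_yz_+\to0$. So $z_+^2\le Cs^{-2}+o(1)|z-\xi_2|$.

Let $\rho=(L+s_+)^{-3/2}$, which is admissible for large $L$. For each $\delta>0$ we have shown that
\[
z^2\le C_\delta\rho\omega_3+\delta|z-\xi_2|\qquad\text{everywhere}.
\]
By Taylor's formula and Jensen's inequality, $|z-K\star z|\le CK\star z^2+C\rho$. Apply Lemma \ref{modes} with $m=3$ and use \eqref{exp}. The finite quantity $M(s)=\sup_{s'\le s}\|(z-\xi_2)(s')\|_3/\rho(s')$ then satisfies $M\le C_\delta+C\delta M$. So $M$ is bounded, which proves \eqref{cubic}.

\medskip\noindent\emph{Step 4: proof of \eqref{profile}.}
Let $(x_j,t_j)\to(x_0,T)$ and $\ell_j^2=\Theta(x_j,t_j)$. Then $|\log\ell_j^2|\sim|\log(T-t_j+|x_j-x_0|^2)|$. Along a subsequence,
\[
\frac{T-t_j}{\ell_j^2}\to\vartheta\in[0,1],\qquad\frac{\Lambda|x_j-x_0|^2}{\ell_j^2|\log\ell_j^2|}\to1-\vartheta,
\]
and the rescalings \eqref{resc} converge to $A(t_*-t)^{-a}$ for some $t_*\in[0,\infty]$. Evaluating \eqref{cubic} at $x=x_j$ and $\tau=M\ell_j^2$ gives
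\[
(1+t_*/M)^{-a}=1-a(1-\vartheta)/M+O(M^{-3/2})\qquad\text{for all }M\ge1.
\]
So $t_*=1-\vartheta$. We must show that $u_j(0,\bar t_j)\to A$, where $\bar t_j=(t_j-T)/\ell_j^2\to-\vartheta$. If $\vartheta>0$, this follows from locally uniform convergence.

If $\vartheta=0$, the limit is bounded. By Lemma \ref{small}, $u_j$ and $v_j$ are then uniformly bounded near $x=0$ up to time $0$. By this and \eqref{typeI}, the times in $(-\delta,\bar t_j)$ contribute to $J_\alpha v_j^\lambda(0,\bar t_j)$ at most
\[
C\delta^\alpha+C\int_0^\delta r^{-a-1}e^{-c/r}\,dr.
\]
The contribution of earlier times converges by dominated convergence. Letting $\delta\to0$, we get $u_j(0,\bar t_j)\to A$. The argument for $v$ is the same.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
If $\alpha+\beta\to\infty$ with $\lambda,\sigma$ fixed, then $a,b\to\infty$. Since $\Gamma(x+\zeta)/\Gamma(x)\sim x^\zeta$, we get $\widehat K(\zeta)\to\theta^{1-\zeta}$ locally uniformly. By Hurwitz's theorem there is a root near $1+2\pi i/\log\theta$.

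Now let $\zeta_0$ be a nonreal root with $\operatorname{Re}\zeta_0>\frac12$. Since $K>0$, we have $\operatorname{Re}\zeta_0<1$. Choose $\mu\in(\frac12,\operatorname{Re}\zeta_0)$ such that no root has real part $\mu$. Choose $\varphi$ with so short a time support that $F_{\zeta_0}(0)\ne0$. We claim there is $\delta>0$ such that
\begin{equation}\label{osc}
\limsup_{s\to\infty}|w(0,s)-1|>\delta\qquad\text{for all }d\in\cG_*\cap\cO,
\end{equation}
where $w$ is centered at the unique blow-up point.

Suppose \eqref{osc} fails for some $d$ and a small $\delta$. By Theorem \ref{thm1}(iii) and boundedness, $|w-1|+|\tilde w-1|\le C\delta\omega_1$ for large $s$. Take bumps of radii $\ell$ and $\ell/2$, centered within $o(\ell)$ of $x_0$, with $\ell$ small. Let $Z$ be as in \eqref{slow}, with source $S$. Put
\[
s_1=-2\log\ell,\qquad E=e^{\mu(s-s_1)},\qquad M=1+\sup_{|y|\le R}|Z|/E<\infty.
\]
By Lemma \ref{tail}, $Z=O_*(ME)$. As in \eqref{Lexp},
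\[
X:=Z-K\star Z=S+O_*(\delta ME).
\]
Here and below the constants depend only on $\cO$, $\mu$ and $\varphi$.

We have $\Pi_0Z-K*\Pi_0Z=\Pi_0X$, and $1-\widehat K$ has no zero on the line $\operatorname{Re}\zeta=\mu$. By Wiener's lemma, $|\Pi_0Z|\le C(1+\delta M)E$. Also
\[
(1-\Pi_0)Z=\sum_{j\ge0}K^{*j}\star(1-\Pi_0)X=O_*((1+\delta M)E),
\]
by Lemma \ref{ou}, since $\widehat K(\mu+\frac12)<1$. Thus $M\le C(1+\delta M)$, and so $M\le C$ if $\delta$ is small.

The Laplace transform of $\Pi_0X$ vanishes at $1$ and at $\zeta_0$. By Remark \ref{bump}, as $\ell\to0$,
\[
(\gamma_1+4^{-\zeta}\gamma_2)F_\zeta(0)=O(\delta)+o(1)\qquad\text{for }\zeta=1,\zeta_0.
\]
Since $|4^{-\zeta_0}|\ne4^{-1}$, this is impossible for a unit vector if $\delta$ is small. This proves \eqref{osc}.

On $\cG_1$, both $x_0$ and $T$ depend continuously on $d$. So for each $j$, the set of $d\in\cG_1\cap\cO$ with $|w(0,s)-1|>\delta$ for some $s>j$ is relatively open. It is dense by \eqref{osc}. Countably many sets $\cO$ cover $\cG$, and therefore $w(0,s)\not\to1$ on a residual subset of $\cG$.

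Finally, $w(0,s)$ can have no other limit $L$. Indeed, $LA|t|^{-a}$ would be a nonzero blow-up limit, and this forces $L=1$. Theorem \ref{thm1}(ii) completes the proof.
\end{proof}

\appendix

\section{Auxiliary lemmas}\label{secA}

Here we prove the linear estimates used above.

\begin{lem}\label{reg}
There is $\eps>0$ with the following property. If $|F|\le C_0|t|^{-a-\alpha}$ for $t<0$, then $J_\alpha F\in C^\eps_{\rm loc}$. If also $F\in C^\gamma_{\rm loc}$, then $J_\alpha F\in C^{\gamma+\eps}_{\rm loc}$. Both statements hold with the corresponding local bounds. The same is true with $(b,\beta)$ in place of $(a,\alpha)$.
\end{lem}

\begin{proof}
Split $\Phi_\alpha$ by a smooth cutoff near the origin. Each derivative of the outer part has $L^1(\R^n)$ norm at most $C(1+t)^{\alpha-1}$, so this part contributes a smooth function. The inner part $\Phi$ has compact support. Treating $t<2|h|$ and $t>2|h|$ separately, one finds $\|\Phi(\cdot+h)-\Phi\|_{L^1}\le C|h|^{2\eps}$ for $h\in\R^{n+1}$, whenever $2\eps<\min\{\alpha,\frac12\}$. Convolution with such a kernel gains $\eps$ derivatives in the H\"older scale.
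\end{proof}

\begin{lem}\label{tail}
For each $C_1$ there are $m\ge3$ and $R$ such that, for all admissible $\rho$,
\[
C_1\cM(\rho\omega_m)\le\tfrac12\rho\omega_m\qquad\text{for }|y|\ge R.
\]
Suppose moreover that $|F|\le C_1\cM F+\rho$, that $|F|\le\rho$ for $|y|\le R$, and that $F/\rho$ is bounded on $\R^n\times(-\infty,s]$ for each $s$. Then $|F|\le2\rho\omega_m$.
\end{lem}

\begin{proof}
We have $|y+y'|^m\le2|y|^m+C_m|y'|^m$. So both $\cP_r\omega_m$ and $(\cP_r\omega_m^\sigma)^{1/\sigma}$ are at most $2e^{-mr/2}|y|^m+C_m$. Hence
\[
\cM(\rho\omega_m)\le\rho\bigl(C\widehat k_1(\tfrac m2-\nu)|y|^m+C_m\bigr),
\]
with $C$ independent of $m$. Choose $m$ large, and then $R$. For the second statement, the supremum $M$ of $|F|/(\rho\omega_m)$ up to time $s$ satisfies $M\le\frac12M+1$.
\end{proof}

The next estimate is essentially in \cite{BK}. Let $\Pi_{\ge j}=1-\sum_{i<j}\Pi_i$.

\begin{lem}\label{ou}
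If $m\ge j$, then $\|\cP_r\Pi_{\ge j}F\|_m\le Ce^{-jr/2}\|F\|_m$.
\end{lem}

\begin{proof}
Let $\|F\|_m=1$, $H=\Pi_{\ge j}F$ and $\eps=e^{-r/2}$. Then $|\cP_rH(y)|\le C(1+\eps^m|y|^m)$, which suffices when $\eps(1+|y|)\ge\frac12$. For smaller $\eps$, regard
\[
\cP_rH(y)=\int H(y')\Phi_1(y'-\eps y,1-\eps^2)\,dy'
\]
as a function of $\eps$. Its derivatives of order less than $j$ vanish at $\eps=0$, because $H$ is orthogonal to polynomials of degree less than $j$. Its $j$th derivative is at most $C(1+|y|)^j$ in this range. Apply Taylor's theorem.
\end{proof}

\begin{lem}\label{modes}
Suppose $\alpha,\beta\le1$, and let $G(r)=D^{-1}\int_r^\infty e^{r-r'}K(r')\,dr'$. Let $Z$ be bounded on $\R^n\times(-\infty,s]$ for each $s$. Put $X=Z-K\star Z$, and define the modes of $Z$ by $\xi_j=\Pi_j(G\star Z)$. Then
\begin{equation}\label{modeeq}
\xi_j'=(1-j/2)\xi_j+D^{-1}\Pi_jX,
\end{equation}
and, for $m\ge3$ and admissible $\rho$,
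\[
\|(Z-\xi_0-\xi_1-\xi_2)(s)\|_m\le C_m\rho(s)\sup_{s'\le s}\frac{\|X(s')\|_m}{\rho(s')}.
\]
\end{lem}

\begin{proof}
We first locate the zeros of $1-\widehat K$ in $\operatorname{Re}\zeta\ge-\nu$. The functions $e^{\nu r}k_i(r)$ are strictly decreasing. So $\operatorname{Im}\widehat k_i(\zeta)<0$ when $\operatorname{Im}\zeta>0$ in this half-plane. The arguments of the two factors then add up to a number in $(-2\pi,0)$, so $\widehat K(\zeta)\ne1$. On the real axis $\widehat K'<0$. Hence the only zero is the simple zero $\zeta=1$.

Let $\mathcal W$ be the algebra of functions $c+\widehat k$ with $\int e^{\nu r}|k|\,dr<\infty$. If such a function vanishes at $1$, its quotient by $\zeta-1$ lies in $\mathcal W$, being the transform of $-\int_r^\infty e^{r-r'}k(r')\,dr'$. In particular
\[
\widehat G=\frac{1-\widehat K}{D(\zeta-1)},\qquad\widehat G(1)=1.
\]
By the Paley--Wiener theorem \cite[Chapter 2]{GLS}, an element of $\mathcal W$ with $c\ne0$ and no zeros in $\operatorname{Re}\zeta\ge-\nu$ is invertible in $\mathcal W$. This applies to $(1-\widehat K)(\zeta+1)/(\zeta-1)$. It follows that $(1-\widehat G)/(1-\widehat K)\in\mathcal W$. If $\mathcal R$ is the corresponding measure and $\xi=G\star Z$, then
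\[
Z=\xi+\mathcal R\star X.
\]

The formula for $\widehat G$ also gives, for every $L>0$,
\[
\xi(s)=e^L\cP_L\xi(s-L)+D^{-1}\int_0^Le^r\cP_rX(s-r)\,dr,
\]
because the kernels acting on $Z$ on the two sides have the same transform. Applying $\Pi_j$ gives \eqref{modeeq}. Now apply $\Pi_{\ge3}$, let $L\to\infty$, and use Lemma \ref{ou}. We obtain
\[
\|\Pi_{\ge3}\xi(s)\|_m\le C\int_0^\infty e^{-r/2}\|X(s-r)\|_m\,dr.
\]
Since $\nu<\frac12$, the estimate follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} P. Baras and L. Cohen, Complete blow-up after $T_{\max}$ for the solution of a semilinear heat equation, J. Funct. Anal. 71 (1987).

\bibitem{BP} J. M. Borwein and D. Preiss, A smooth variational principle with applications to subdifferentiability and to differentiability of convex functions, Trans. Amer. Math. Soc. 303 (1987).

\bibitem{BK} J. Bricmont and A. Kupiainen, Universality in blow-up for nonlinear heat equations, Nonlinearity 7 (1994).

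\bibitem{FP} R. Ferreira and A. de Pablo, Blow-up for a fully fractional heat equation, Discrete Contin. Dyn. Syst. 44 (2024).

\bibitem{FRS} A. Figalli, X. Ros-Oton and J. Serra, Generic regularity of free boundaries for the obstacle problem, Publ. Math. IH\'ES 132 (2020).

\bibitem{FK} S. Filippas and R. V. Kohn, Refined asymptotics for the blowup of $u_t-\Delta u=u^p$, Comm. Pure Appl. Math. 45 (1992).

\bibitem{FL} S. Filippas and W. Liu, On the blowup of multidimensional semilinear heat equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 10 (1993).

\bibitem{GNZ} T.-E. Ghoul, V. T. Nguyen and H. Zaag, Construction and stability of blowup solutions for a non-variational semilinear parabolic system, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018); arXiv:1610.09883.

\bibitem{GK} Y. Giga and R. V. Kohn, Nondegeneracy of blowup for semilinear heat equations, Comm. Pure Appl. Math. 42 (1989).

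\bibitem{GLS} G. Gripenberg, S.-O. Londen and O. Staffans, Volterra Integral and Functional Equations, Cambridge University Press, 1990.

\bibitem{GOX} Yahong Guo, Y. Ouyang and J. Xie, An optimal Liouville theorem for the fully fractional heat equation, arXiv:2611.26767.

\bibitem{GPWY} Yuxia Guo, S. Peng, W. Wang and T. Yuan, The parabolic Lane--Emden conjecture for $n\ge6$, arXiv:2612.25960.

\bibitem{HV1} M. A. Herrero and J. J. L. Vel\'azquez, Generic behaviour of one-dimensional blow up patterns, Ann. Scuola Norm. Sup. Pisa (4) 19 (1992), 381--450.

\bibitem{HV2} M. A. Herrero and J. J. L. Vel\'azquez, Explosion de solutions d'\'equations paraboliques semilin\'eaires supercritiques, C. R. Acad. Sci. Paris 319 (1994).

\bibitem{Ko} V. A. Kozlov, On Kneser solutions of higher order nonlinear ordinary differential equations, Ark. Mat. 37 (1999).

\bibitem{MM} H. Matano and F. Merle, Threshold and generic type I behaviors for a supercritical nonlinear heat equation, J. Funct. Anal. 261 (2011).

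\bibitem{MZ} F. Merle and H. Zaag, Stability of the blow-up profile for equations of the type $u_t=\Delta u+|u|^{p-1}u$, Duke Math. J. 86 (1997).

\bibitem{Q} P. Quittner, Optimal Liouville theorems for superlinear parabolic problems, Duke Math. J. 170 (2021).

\bibitem{SWWY} Y. Sire, J. Wei, K. Wu and Z. Ye, Giga--Kohn-type results for the fully fractional heat equation, arXiv:2607.16785.

\bibitem{T1} S. D. Taliaferro, Pointwise bounds and blow-up for nonlinear fractional parabolic inequalities, J. Math. Pures Appl. 133 (2020).

\bibitem{T2} S. D. Taliaferro, Pointwise bounds and blow-up for systems of nonlinear fractional parabolic inequalities, arXiv preprint, March 2019.

\end{thebibliography}

\end{document}
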